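\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{notation}[theo]{Notation}
\numberwithin{equation}{section}

\newcommand{\Br}{{\rm Br}}
\newcommand{\inv}{{\rm inv}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\fil}{{\rm fil}}
\newcommand{\rsw}{{\rm rsw}}
\newcommand{\A}{\mathcal A}
\newcommand{\X}{\mathcal X}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\F}{{\bf F}}

\begin{document}

\title[Primes in the Brauer--Manin obstruction]{The primes in the Brauer--Manin obstruction on $K3$ surfaces with complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $K3$ surface with complex multiplication, we show that there is an integer $N$ with the following property: on every model of the surface, over every number field, the Brauer--Manin obstruction to the Hasse principle is detected by the $N$-primary part of the Brauer group.

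For diagonal quartic surfaces one can take $N=2$. This answers the question of Creutz and Viray for these surfaces over all number fields. For polarized $K3$ surfaces with potentially good reduction everywhere, the primes up to $263$ suffice.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over a number field $K$. If $B$ is a subgroup of $\Br(X)$, let $X({\bf A}_K)^B$ be the set of adelic points orthogonal to $B$. Let us say that an integer $N$ {\it captures the obstruction} on $X$ if the following two conditions hold.

\medskip
(a) If $X({\bf A}_K)^{\Br(X)[N^\infty]}\neq\varnothing$, then $X({\bf A}_K)^{\Br(X)}\neq\varnothing$.

(b) If $X({\bf A}_K)\neq\varnothing$, then some adelic point is orthogonal to all the classes of order prime to $N$.

\medskip
Creutz and Viray \cite{CV} asked when the primes dividing the degree are enough.

\medskip
{\bf Question 1.} Does the degree of $X$ capture the obstruction?

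\medskip
The answer is yes for torsors under abelian varieties, and for Kummer varieties attached to $2$-coverings (see \cite{CV} with its appendix, and \cite{SZ}; see also \cite{N} for fibrations). These results rest on a group law. For $K3$ surfaces of degree $2$ the answer is no: Corn and Nakahara \cite{CN}, and Berg and V\'arilly-Alvarado \cite{BVA}, found obstructions of order $3$.

The basic test case is that of the diagonal quartic surfaces
\begin{equation}\label{quartic}
a_0x_0^4+a_1x_1^4+a_2x_2^4+a_3x_3^4=0 .
\end{equation}
For $K=\Q$, Ieronymou and Skorobogatov \cite{IS} computed the odd torsion of the Brauer group, and found that it never obstructs the Hasse principle. Over larger fields, classes of every order occur. Ieronymou \cite{I} proved that an $\ell$-primary class, with $\ell$ odd, has constant evaluation at the places not above $\ell$, and treated the remaining places under a condition on the coefficients. We need no condition (see Theorem \ref{diagonal}).

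\medskip
\noindent
{\bf Theorem 1.} {\it The integer $2$ captures the obstruction on every diagonal quartic surface over every number field.}

\medskip
The surfaces (\ref{quartic}) are all models of one $K3$ surface over $\overline\Q$, which has complex multiplication by $\Q(i)$. This leads to a second question.

\medskip
{\bf Question 2.} Let $X_0$ be a $K3$ surface over $\overline\Q$. Does a single integer capture the obstruction on all the models of $X_0$, over all number fields?

\medskip
We prove the following (see Theorem \ref{main} and Corollary \ref{CM}).

\medskip
\noindent
{\bf Theorem 2.} {\it The answer to Question 2 is yes if $X_0$ has complex multiplication. More generally, it is yes if $X_0$ has finite local monodromy at every finite place.}

\medskip
If there is no bad reduction, then the integer depends neither on the surface nor on its degree (see Theorem \ref{absolute}).

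\medskip
\noindent
{\bf Theorem 3.} {\it Let $(X,h)$ be a polarized $K3$ surface over a number field, with potentially good reduction at every finite place. Then the product of the primes $\leqslant 263$ captures the obstruction on $X$.}

\medskip
These theorems cannot be obtained by bounding the Brauer group, which is unbounded as the field varies. Nor can one show that the classes of large prime order have constant evaluation. Indeed, Bright and Newton proved that after an extension of the ground field, every place of good ordinary reduction above $p$ carries a $p$-primary class with non-constant evaluation (\cite{BN}, Theorem C).

We show instead that there is always a local point at which all these classes take their expected value. Recall that the second Chern class $c_2(X)$ is a zero-cycle class of degree $24$. The simplest case of the local result is as follows (see Corollary \ref{wild corollary}).

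\medskip
\noindent
{\bf Theorem 4.} {\it Let $k$ be a finite extension of $\Q_p$ with $p\geqslant5$, and let $X$ be a $K3$ surface over $k$ with good reduction. Then every residue disc of $X(k)$ contains a point $P$ such that $24\,\A(P)=\A(c_2(X))$ for all $\A\in\Br(X)$ of $p$-power order.}

\medskip
There is no restriction on the ramification of $k$. The proof uses Kato's refined Swan conductor \cite{K} and the evaluation formula of \cite{BN}. We compute the second differences of the evaluation map (\S\ref{swan}), and deduce a bound for exponential sums that is strong enough to handle the whole Brauer group at once (\S\ref{wild}). The classes of order prime to $p$ are dealt with in \S\ref{good} and \S\ref{monodromy}, and the global results are in \S\ref{global} and \S\ref{diagonal section}.

Surfaces with infinite local monodromy at some place are not treated here. We also do not decide whether the integer in Theorem 2 can be bounded in terms of the degree alone.

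\section{Neutral points}\label{neutral}

\begin{notation}
Throughout, $k$ is a finite extension of $\Q_p$, with ring of integers $O_k$, uniformizer $\pi$, and residue field $\F$ of order $q$. The $\ell$-primary part of an abelian group $M$ is written $M\{\ell\}$.
\end{notation}

Let $X$ be smooth and projective over a field. If $z$ is a zero-cycle and $\A\in\Br(X)$, then evaluation and corestriction give an element $\A(z)$ of the Brauer group of the field. It only depends on the rational equivalence class of $z$. For this, and for residues and purity, see \cite{CTS2}.

Fix a zero-cycle $z$ of positive degree, and let $\ell$ be a prime not dividing ${\rm deg}(z)$. We call $\A$ {\it normalized} if $\A(z)=0$. Every class in $\Br(X)\{\ell\}$ is the sum of a constant class and a normalized one. For $K3$ surfaces we take $z=c_2(X)$, as suggested by the work of Beauville and Voisin \cite{BV}, except in \S\ref{diagonal section}.

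\begin{defn}
Let $X$ be defined over $k$. A point $P\in X(k)$ is {\it $\ell$-neutral} if $\A(P)=0$ for all normalized $\A\in\Br(X)\{\ell\}$. A class is {\it essentially constant} if it is the sum of a constant class and a class that vanishes at every closed point.
\end{defn}

\begin{lemma}\label{constant}
Let $\A\in\Br(X)\{\ell\}$ be normalized. If $\A$ becomes essentially constant over an extension $k'/k$ of degree prime to $\ell$, then $\A$ vanishes on $X(k)$.
\end{lemma}

\noindent{\bf Proof.}
There exists $c\in\Br(k')\{\ell\}$ such that $\A_{k'}-c$ vanishes at all closed points. Evaluating at $z$ gives ${\rm deg}(z)c=0$, so $c=0$. Hence $[k':k]\,\inv\,\A(P)=0$ for all $P\in X(k)$.

\begin{prop}\label{criterion}
Let $X$ be defined over a number field $K$, and let $N$ be divisible by the primes dividing $2\,{\rm deg}(z)$. Suppose that for every finite place $v$ and every $P\in X(K_v)$ there exists $P'\in X(K_v)$ such that

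{\rm (i)} $\A(P')=\A(P)$ for all $\A\in\Br(X)[N^\infty]$;

{\rm (ii)} $P'$ is $\ell$-neutral for all $\ell\nmid N$.

\noindent Then $N$ captures the obstruction on $X$.
\end{prop}

\noindent{\bf Proof.}
Given an adelic point $(P_v)$, replace $P_v$ by $P_v'$ at each finite place. This does not change the pairing with $\Br(X)[N^\infty]$. Let $\ell\nmid N$. A normalized $\ell$-primary class vanishes on the new point at the finite places by (ii), and at the infinite places because $\ell$ is odd. Constant classes are orthogonal to all adelic points. This proves (a) and (b).

\section{Potentially good reduction}\label{good}

A {\it polarization} of a $K3$ surface $X$ is a primitive ample class $h\in{\rm Pic}(\overline X)$ fixed by the Galois group. We say that $X/k$ has {\it good reduction} if it has a smooth projective model over $O_k$. We say that $(X,h)$ has good reduction if moreover the model can be chosen so that $h$ is ample on the special fibre.

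We use the following facts. A $K3$ surface $Y$ over an algebraically closed field is simply connected, and $H^0(Y,\Omega^1_Y)=0$ (see \cite{H}, Chapter 9). The polarized $K3$ surfaces of a given degree form a separated Deligne--Mumford stack $\mathcal M$ over $\Z$ (see \cite{R}, and \cite{H}, Chapter 5). The group ${\rm Aut}(Y)$ acts faithfully on the second \'etale cohomology group, with integral characteristic polynomials, so it has no element of prime order $>23$. In characteristic $>3$, its elements of finite order have order at most $66$ (see \cite{Ke} for both statements).

\medskip
Suppose that $(X,h)$ has good reduction over a finite Galois extension $k_1/k$, with model $\X$ and geometric special fibre $Y$. Since $\mathcal M$ is separated, the action of ${\rm Gal}(k_1/k)$ on $X_{k_1}$ extends to $\X$. In particular, the inertia group $I$ acts on $Y$.

\begin{lemma}\label{descent}
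Suppose that the image of $I$ in ${\rm Aut}(Y)$ has order $e$ prime to $p$. Then $(X,h)$ has good reduction over $k'=k(\mu_e,\pi^{1/e})$, and the action of ${\rm Gal}(k'/k)$ extends to the model.
\end{lemma}

\noindent{\bf Proof.}
Let $R$ be the ring of integers of $k_1^{\rm ur}$, and let $A$ be the strictly henselian local ring of $\mathcal M$ at $(Y,h)$. The polarized model $\X_R$, together with the identification of its special fibre with $Y$, has no non-trivial automorphism. It is classified by a local homomorphism $\varphi:A\to R$.

Let $I_0$ be the kernel of $I\to{\rm Aut}(Y)$. For $\sigma\in I_0$ we have $\sigma\varphi=\varphi$, so $\X_R$ comes from a model over $R^{I_0}$. The resulting action of $I_0$ on $\X_R$ agrees with the given one, because both are trivial on $Y$. Thus $(X,h)$ has a smooth model over $R^{I_0}$, which is the ring of integers of $k^{\rm ur}(\pi^{1/e})$.

This model is defined over a finite unramified extension of $k'$. By separatedness it carries a Galois descent datum, so it descends to $O_{k'}$. The last assertion also follows from separatedness.

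\medskip
The next lemma is well known (see \cite{CTS1}).

\begin{lemma}\label{smooth}
If $X$ has good reduction and $\ell\ne p$, then every class in $\Br(X)\{\ell\}$ is essentially constant.
\end{lemma}

\noindent{\bf Proof.}
The geometric special fibre is simply connected, so the residue of the class lies in $H^1(\F,\Q_\ell/\Z_\ell)=\Br(k)\{\ell\}$. After subtracting this constant, the class extends to the model by purity. It then vanishes at all closed points, because the ring of integers of a local field has trivial Brauer group.

\begin{prop}\label{tame good}
Suppose that $(X,h)$ has potentially good reduction. If $\ell>23$ and $\ell\neq p$, then every point of $X(k)$ is $\ell$-neutral.
\end{prop}

\noindent{\bf Proof.}
Let $k'$ be the fixed field of a Sylow $\ell$-subgroup of ${\rm Gal}(k_1/k)$. The inertia group of $k_1/k'$ is an $\ell$-group, hence it acts trivially on $Y$. By Lemma \ref{descent} with $e=1$, the surface has good reduction over $k'$. Now apply Lemmas \ref{smooth} and \ref{constant}.

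\section{Finite monodromy}\label{monodromy}

In this section, good reduction is replaced by a cohomological hypothesis. The price is a finite set of primes $\ell$, and the point is that this set does not grow with the field.

\begin{defn}
A $K3$ surface $X/k$ has {\it finite monodromy} if, for all $\ell\neq p$, the inertia group acts on $H^2(\overline X,\Q_\ell)$ through a finite quotient.
\end{defn}

\begin{prop}\label{finite}
Suppose that $X/k$ has finite monodromy. There exist a finite extension $k_1/k$ and an integer $M\geqslant1$ such that for all primes $\ell\nmid pM$ and all finite extensions $k'/k_1$, every class in $\Br(X_{k'})\{\ell\}$ is essentially constant.
\end{prop}

\noindent{\bf Proof.}
By \cite{dJ}, Theorem 6.5, there are a finite extension $k_1/k$, a projective strictly semistable scheme $\mathcal Z$ over $O_{k_1}$ with geometrically connected generic fibre $Z$, and a generically finite surjective morphism $f:Z\to X_{k_1}$. After an unramified extension, the components $V_1,\dots,V_r$ of the special fibre are geometrically irreducible, and there is a hyperplane section $\mathcal C$ of $\mathcal Z$ transversal to all the strata of the special fibre.

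Then $\mathcal C$ is a strictly semistable curve. Its special fibre is connected, and its components $C_i=\mathcal C\cap V_i$ are geometrically irreducible. The kernel of the matrix $(C_i\cdot C_j)$ is spanned by $(1,\dots,1)$. Let $\Phi$ be the torsion subgroup of its cokernel, and set $M=|\Phi|\,{\rm deg}(f)$.

Let $\ell\nmid pM$. By \cite{RZ}, the inertia group of $k_1$ acts unipotently on $H^2(\overline Z,\Q_\ell)$, and this representation satisfies the weight-monodromy conjecture. Its direct summand $H^2(\overline X,\Q_\ell)$ is therefore unramified and pure of weight $2$. If $m$ is a power of $\ell$, then $H^2(\overline X,\mu_m)=H^2(\overline X,\Z_\ell(1))/m$ is unramified too.

Since $H^1(\overline X,\mu_m)=0$, for every finite extension $k'/k_1$ we have an exact sequence
$$\Br(k')[m]\to H^2(X_{k'},\mu_m)\to H^2(\overline X,\mu_m)^{{\rm Gal}(\overline k/k')}\to0 .$$
The last group is unchanged if $k'$ is replaced by its maximal subfield unramified over $k_1$. Up to constants, all the classes of $\Br(X_{k'})[m]$ thus come from this subfield. So we may assume that $k'/k_1$ is unramified, and we extend the scalars of $\mathcal Z$ and $\mathcal C$ to $O_{k'}$.

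Let $V_i^\circ$ be the complement in $V_i$ of the other components. We have $H^2(X_{k_1^{\rm ur}},\mu_m)=H^2(\overline X,\mu_m)$. Pulling back to $Z$ and taking the residue gives Frobenius-equivariant maps
$$H^2(\overline X,\mu_m)\to H^1(\overline{V_i^\circ},\Z/m).$$
Their limit is a map $H^2(\overline X,\Z_\ell(1))\to H^1(\overline{V_i^\circ},\Z_\ell)$. The source has weight $0$, and the target is torsion free with weights $\geqslant1$. So the limit is zero, and hence so is each of the maps.

Let $\A\in\Br(X_{k'})[m]$. We have just seen that the residue of $f^*\A$ along $V_i^\circ$ is geometrically trivial. Hence it is the residue of a constant class $c_i\in\Br(k')[m]$. If $Q$ is a closed point of $Z$ that specializes into $V_i^\circ$, it follows that the value of $f^*\A$ on the cycle $Q$ is ${\rm deg}(Q)c_i$.

On $\mathcal C$, the divisor $C_j$ is linearly equivalent to a horizontal divisor $D_j$ that avoids the nodes of the special fibre. On the generic fibre, $D_j$ is principal. Evaluating $f^*\A$ on it gives
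$$\sum_i(C_i\cdot C_j)\,c_i=0\qquad\hbox{for all }j.$$
As $\ell\nmid|\Phi|$, all the $c_i$ are equal to the same class $c$. By purity $f^*\A-c$ extends to $\mathcal Z$, so it vanishes on all zero-cycles of $Z$. Finally, $f_*f^*$ is multiplication by ${\rm deg}(f)$ on ${\rm CH}_0(X_{k'})$, and corestriction is injective on the Brauer groups of local fields. Therefore $\A-c$ vanishes at every closed point.

\section{Residue discs}\label{discs}

\begin{defn}
A {\it tame model} of a $K3$ surface $X/k$ consists of a finite tamely ramified Galois extension $k'/k$, with group $G$, and a smooth projective model $\X$ of $X_{k'}$ to which the action of $G$ extends. The {\it residue disc} $D(P)$ of $P\in X(k)$ is the set of points of $X(k)$ having the same reduction $P_0$ on $\X$ as $P$.
\end{defn}

Fix a tame model and a point $P$. Let $\varpi$ be a uniformizer of $k'$, let $\F'$ be its residue field, and let $e$ be the ramification index of $k'/k$.

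\begin{lemma}\label{coordinates}
There exist integers $1\leqslant a,b\leqslant e$, a $G$-stable affine neighbourhood $\mathcal U$ of $P_0$, and \'etale coordinates $x,y$ on $\mathcal U$ that vanish at $P$, such that
$$u=\varpi^{-a}x\qquad\hbox{and}\qquad v=\varpi^{-b}y$$
are $G$-invariant. The functions $u,v$ give a homeomorphism $D(P)\to O_k^2$.
\end{lemma}

\noindent{\bf Proof.}
Take a $G$-stable affine neighbourhood, and let $J$ be the ideal of the section $P$. The cotangent space $W=J/(J^2+\varpi J)$ has dimension $2$ over $\F'$. It is a direct sum of eigenspaces for the inertia group, whose characters are the powers of the character on $\varpi O_{k'}/\varpi^2O_{k'}$. By Hilbert's Theorem 90, $W$ has a basis of the form $\varpi^a\overline u,\varpi^b\overline v$, with $1\leqslant a,b\leqslant e$, where $\overline u\in\varpi^{-a}O_{k'}\otimes W$ and $\overline v\in\varpi^{-b}O_{k'}\otimes W$ are $G$-invariant.

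The ring $O_{k'}$ has an element of trace $1$, so taking invariants is exact on $O_{k'}$-modules with a semilinear $G$-action. Thus $\overline u,\overline v$ lift to invariant elements $u\in\varpi^{-a}J$ and $v\in\varpi^{-b}J$. After shrinking the neighbourhood, $x$ and $y$ are \'etale coordinates.

By Hensel's lemma, $(x,y)$ identifies the points of $X(k')$ reducing to $P_0$ with $(\varpi O_{k'})^2$. Such a point is fixed by $G$ if and only if the values of $u$ and $v$ lie in $k$. Since $1\leqslant a,b\leqslant e$, this means that they lie in $O_k$.

\begin{lemma}\label{disc constant}
Every class in $\Br(X)$ of order prime to $p$ is constant on $D(P)$.
\end{lemma}

\noindent{\bf Proof.}
Let $R$ be the $\pi$-adic completion of $O_k[u,v]$. The homomorphism
$$\mathcal O(\mathcal U)\to O_{k'}[[x,y]]\to R\otimes_{O_k}O_{k'}$$
is $G$-equivariant. It gives a morphism ${\rm Spec}\,R[1/\pi]\to X$ that induces the above parametrization of $D(P)$. The ring $R$ is regular, and $R/\pi=\F[u,v]$. For $m$ prime to $p$ we have $H^1({\bf A}^2_\F,\Z/m)=H^1(\F,\Z/m)$. So, up to a constant, the pull-back of the class extends to ${\rm Spec}\,R$, and then vanishes at all $O_k$-points.

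\section{Swan conductors and second differences}\label{swan}

In this section $p$ is odd. Let $\mathcal U$ be a smooth model over $O_k$ of a geometrically irreducible surface $U$, not necessarily proper. Assume that its special fibre is geometrically irreducible, with function field $F$. Let $O_L$ be the henselization of the local ring at the generic point of the special fibre, and let $L$ be its field of fractions.

We recall what we need from \cite{K} and \cite{BN}, \S2. Set $H^i(L)=H^i(L,\Q/\Z(i-1))$, so that $H^2(L)=\Br(L)$; braces denote cup products. There are a surjection $\Omega_F^{i-1}\to H^i(F)[p]$ and a canonical lifting $H^i(F)\to H^i(L)$; we write $\iota$ for their composition. The group $\Br(L)$ has an increasing exhaustive filtration $\fil_n$, $n\geqslant0$. The {\it conductor} of a class is the least $n$ such that it lies in $\fil_n$. For $n\geqslant1$, the refined Swan conductor is an injective homomorphism
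$$\rsw_n:\fil_n/\fil_{n-1}\to\Omega^2_F\oplus\Omega^1_F .$$
If $\A\in\fil_n$ and $\rsw_n(\A)=(\eta,\beta)$, then for all $w\in O_L$ we have
\begin{equation}\label{definition}
\{\A,1+\pi^nw\}=\iota(\overline w\eta)+\{\iota(\overline w\beta),\pi\}.
\end{equation}
In particular, $\{\A,1+\pi^{n+1}w\}=0$. The expression $\pi^{-n}(\eta+\beta\wedge{\rm dlog}\,\pi)$ does not depend on the choice of $\pi$. (Other sign conventions would not affect what follows.)

\begin{theo}[Kato, Bright--Newton]\label{BN}
Let $\A\in\Br(U)$.

{\rm (i)} If $\A\in\fil_0$, then it has a residue in $H^1(\mathcal U_\F,\Q/\Z)$. If this residue lies in $H^1(\F,\Q/\Z)$, then $\A$ is constant on $\mathcal U(O_{k'})$ for every finite extension $k'/k$.

{\rm (ii)} Let $\A\in\fil_n$ with $n\geqslant1$, and $\rsw_n(\A)=(\eta,\beta)$. Then $\eta$ and $\beta$ are regular on the special fibre. If $\beta=0$ and $\eta\neq0$, then $p$ divides $n$.

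{\rm (iii)} With $\A$ as in {\rm (ii)}, let $P,Q\in\mathcal U(O_k)$ be congruent modulo $\pi^n$, and let $\xi$ be the tangent vector $(Q-P)/\pi^n$ at their reduction. Then
$$\inv\,\A(Q)-\inv\,\A(P)={1\over p}\Tr_{\F/\F_p}\,\beta(\xi).$$
\end{theo}

\noindent{\bf Proof.} See \cite{BN}, Theorems A and B and the remarks following them.

\medskip
For $\eta\in\Omega^2_F$, set $\langle\eta\rangle=\{\iota(\eta),\pi\}\in H^4(L)$. As $\Omega_F^3=0$ and $p$ is odd, (\ref{definition}) gives, for $g\in O_L^\times$,
\begin{equation}\label{pairings}
\{\A,1+\pi^nw,\pi\}=\langle\overline w\eta\rangle,\qquad
\{\A,1+\pi^nw,g\}=-\langle\overline w\beta\wedge{\rm dlog}\,\overline g\rangle .
\end{equation}

\begin{lemma}\label{top}
{\rm (i)} An automorphism of $O_L$ that fixes $\pi$ and is trivial on $F$ acts trivially on $H^4(L)$.

{\rm (ii)} If $\langle\overline w\eta\rangle=0$ for all $\overline w\in F$, then $\eta=0$.
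\end{lemma}

\noindent{\bf Proof.}
Since $[F:F^p]=p^2$, the canonical lifting and the cup product with $\pi$ give an isomorphism $H^4(F)\oplus H^3(F)\to H^4(L)$ (\cite{K}, Proposition 6.1). This implies (i). The group $H^3(F)[p]$ is not zero, as one sees by taking the trace of an iterated residue at a closed point of the special fibre. Hence $\langle\ \rangle$ is not identically zero. Since $\Omega^2_F$ has dimension $1$ over $F$, we obtain (ii).

\medskip
Suppose now that $x,y$ are \'etale coordinates on $\mathcal U$. If $Q\in\mathcal U(O_k)$ and $\gamma,\delta\in\pi O_k$, let $Q(\gamma,\delta)$ be the point with the same reduction as $Q$ and with coordinates $(x(Q)+\gamma,y(Q)+\delta)$. The following formula is related to the description of the case $\beta=0$ in \cite{BN}, which is obtained by blowing up. We compare $\A$ with a translate instead.

\begin{prop}\label{second}
Let $\A\in\Br(U)\{p\}$ lie in $\fil_n$, with $\rsw_n(\A)=(c\,dx\wedge dy,0)$. Let $Q\in\mathcal U(O_k)$ have reduction $Q_0$. Let $\delta\in O_k$ have valuation $j$ with $0<j<n$, and let $\gamma\in\pi^{n-j}O_k$. Then the value of $\inv\,\A$ on the cycle
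$$Q(\gamma,\delta)-Q(\gamma,0)-Q(0,\delta)+Q$$
is equal to
$${j\over p}\,\Tr_{\F/\F_p}\big(c(Q_0)\,\overline{\gamma\delta/\pi^n}\big).$$
\end{prop}

\noindent{\bf Proof.}
Consider the scheme of pairs $(Q_1,Q_2)$ of points of $\mathcal U$ with $x(Q_2)=x(Q_1)$ and $y(Q_2)=y(Q_1)+\delta$. Both projections $p_1,p_2$ to $\mathcal U$ are \'etale, and the diagonal is open and closed in the special fibre. Remove the rest of the special fibre, and let $\mathcal W$ be the connected component containing the diagonal. On its generic fibre, set
$$\Delta=p_2^*\A-p_1^*\A.$$
Write $\delta=\pi^j\epsilon$. By Theorem \ref{BN} (iii) applied to $\mathcal W$, it suffices to show that $\Delta\in\fil_{n-j}$, and that the second component of $\rsw_{n-j}(\Delta)$ is $j\overline\epsilon c\,dx$.

Each projection identifies $O_L$ with the henselian local ring of $\mathcal W$ along its special fibre. Using $p_1$, we can write $\Delta=\sigma\A-\A$, where $\sigma$ is an $O_k$-automorphism of $O_L$, trivial on $F$, with $\sigma x=x$ and $\sigma y=y+\delta$. The coordinates being \'etale, $\sigma$ is the identity modulo $\pi^j$. Set $\tau=\sigma^{-1}$.

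Let $m\geqslant1$, let $w\in O_L$, and set $A=1+\pi^mw$. For $g\in\{\pi,x,y\}$, Lemma \ref{top} (i) gives $\{\sigma\A,A,g\}=\{\A,\tau A,\tau g\}$. Therefore
\begin{equation}\label{two terms}
\{\Delta,A,g\}=\{\A,\tau A/A,\tau g\}+\{\A,A,\tau g/g\}.
\end{equation}
We have $\tau A/A\in1+\pi^{m+j}O_L$. So the first term is zero if $m+j>n$. By (\ref{pairings}), it is also zero if $m+j=n$ and $g\in\{x,y\}$.

The second term is zero unless $g=y$, in which case $\tau g/g=1-t$ with $t=\delta/y$. The Steinberg relations $\{1-tA,tA\}=\{1-t,t\}=0$ give
$$\{A,1-t\}=\Big\{{1-tA\over1-t},\,tA\Big\}
=\Big\{1-{\pi^{m+j}\epsilon w\over y-\delta},\ \pi^j\,{\epsilon A\over y}\Big\}.$$
So this term is zero if $m+j>n$. If $m+j=n$, then by (\ref{pairings}) it is
$$-\langle j\,\overline\epsilon\,\overline w\,c\;dx\wedge{\rm dlog}\,y\rangle.$$

Suppose that $\Delta$ has conductor $m>n-j$. Then (\ref{two terms}) vanishes for all $w$ and all three values of $g$. By (\ref{pairings}) and Lemma \ref{top} (ii) we get $\rsw_m(\Delta)=0$, a contradiction. Hence $\Delta\in\fil_{n-j}$. Now take $m=n-j$, and let $\beta'$ be the second component of $\rsw_m(\Delta)$. The cases $g=x$ and $g=y$ give $\beta'\wedge dx=0$ and $\beta'\wedge dy=j\overline\epsilon c\,dx\wedge dy$. Thus $\beta'=j\overline\epsilon c\,dx$.

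\section{Existence of $p$-neutral points}\label{wild}

Let $X/k$ be a $K3$ surface with a tame model $\X$ over $k'$, and assume that $p$ does not divide $2\,[k':k]\,{\rm deg}(z)$. Let $Y$ be the special fibre. Fix $P\in X(k)$ and coordinates as in Lemma \ref{coordinates}. We write $P(u,v)$ for the point of $D(P)$ with coordinates $(u,v)\in O_k^2$. All conductors are computed on $\X$.

\begin{notation}
For $t\geqslant0$, let $B_t$ be the group of normalized classes in $\Br(X)\{p\}$ of conductor at most $pt$. Set $\kappa=\lfloor(p-1)/e\rfloor$.
\end{notation}

\begin{lemma}\label{graded}
{\rm (i)} The elements of $B_0$ vanish on $X(k)$.

{\rm (ii)} Let $\A\in\Br(X)\{p\}$ have conductor $n\geqslant1$. Then $p$ divides $n$, and $\rsw_n(\A)=(c\,dx\wedge dy,0)$ with $c(P_0)\neq0$. Moreover, $n=a+b+em$ for some $m\in\Z$, and
$$c_0=c(P_0)\,\overline{\varpi^{a+b-n}\pi^m}$$
belongs to $\F^\times$.

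{\rm (iii)} For $t\geqslant1$, the group $B_t/B_{t-1}$ embeds into the additive group $\F$.
\end{lemma}

\noindent{\bf Proof.}
(i) We have $H^1(Y,\Q/\Z)=H^1(\F',\Q/\Z)$. By Theorem \ref{BN} (i), a class of conductor $0$ is essentially constant over $k'$, and Lemma \ref{constant} applies.

(ii) Let $\rsw_n(\A)=(\eta,\beta)$. Both forms are regular on the $K3$ surface $Y$, so $\beta=0$, and $\eta$ vanishes nowhere. By Theorem \ref{BN} (ii), $p$ divides $n$. As $\A$ is defined over $k$, the element $\varpi^{-n}\eta$ is $G$-invariant. Since $dx\wedge dy=\varpi^{a+b}du\wedge dv$, it follows that $c(P_0)\varpi^{a+b-n}$ is a non-zero invariant element of $\varpi^{a+b-n}O_{k'}/\varpi^{a+b-n+1}O_{k'}$. Invariance under inertia shows that $e$ divides $n-a-b$, and invariance under $G$ then shows that $c_0\in\F$.

(iii) By (ii), a non-zero element of $B_t/B_{t-1}$ has conductor exactly $pt$. The map $\A\mapsto c_0$ is additive, and it is injective on this quotient.

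\medskip
Give $u$ the Haar probability measure $du$ on $O_k$. For $v$ we use another measure, in order to avoid the valuations $j$ divisible by $p$, where Proposition \ref{second} gives nothing. Set
$$\mathcal R=\{r\geqslant0\ |\ p\nmid b+er\},$$
and let $\nu$ be the law of $\sum_{r\in\mathcal R}\theta_r\pi^r$, where the $\theta_r$ are independent and uniform in a set of representatives of $\F$. For $\A\in\Br(X)$, set
$$\psi_\A(u,v)=\exp\big(2\boldsymbol\pi i\ \inv\,\A(P(u,v))\big),\qquad
S(\A)=\iint\psi_\A(u,v)\,du\,d\nu(v),$$
where $\boldsymbol\pi=3.14\dots$

\begin{prop}\label{sum}
If $\A\in\Br(X)\{p\}$ has conductor $n=pt$ with $t\geqslant1$, then $|S(\A)|\leqslant q^{-\kappa t/2}$.
\end{prop}

\noindent{\bf Proof.}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
|S(\A)|^2\leqslant\iint\Big(\int\psi_\A(u,v')\,\overline{\psi_\A(u,v)}\,du\Big)\,d\nu(v)\,d\nu(v').
\end{equation}
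Let $v\neq v'$ be in the support of $\nu$. The valuation $r$ of $v'-v$ belongs to $\mathcal R$, so $j=b+er$ is prime to $p$. Suppose that $j<n$. Since $n=a+b+em$ and $a\leqslant e$, we have $r\leqslant m$.

Let $s\in\pi^{m-r}O_k$. We apply Proposition \ref{second} over $k'$, with $Q=P(u,v)$, $\gamma=\varpi^as$ and $\delta=\varpi^b(v'-v)$. Restriction to $k'$ multiplies invariants by $e[\F':\F]$, which is prime to $p$. We find that replacing $u$ by $u+s$ adds
$${1\over p}\Tr_{\F/\F_p}\Big(je^{-1}c_0\ \overline{s(v'-v)/\pi^m}\Big)$$
to $\inv\,\A(P(u,v'))-\inv\,\A(P(u,v))$. This quantity does not depend on $u$, and it is non-zero for a suitable $s$. Hence the inner integral in (\ref{CS}) vanishes.

Thus $|S(\A)|^2$ is at most the probability that $v$ and $v'$ have the same digit $\theta_r$ for all $r\in\mathcal R$ with $b+er<n$. The number of these $r$ is the number of integers $j\equiv b\pmod e$ with $0<j<pt$ and $p\nmid j$. Each of the $t$ intervals between consecutive multiples of $p$ contains at least $\kappa$ such integers. So the probability is at most $q^{-\kappa t}$.

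\begin{theo}\label{local}
Suppose that $|B_t/B_{t-1}|\leqslant g$ for all $t\geqslant1$, and that $q^{\kappa/2}>2g-1$. Then $D(P)$ contains a $p$-neutral point.
\end{theo}

\noindent{\bf Proof.}
Let $Z_T$ be the set of points of $D(P)$ at which all the elements of $B_T$ vanish. By Lemma \ref{graded} (i) and the orthogonality of characters, its measure is
$${1\over|B_T/B_0|}\sum_{\A\in B_T/B_0}S(\A).$$
The zero class contributes $1$ to the sum. At most $(g-1)g^{t-1}$ terms have conductor $pt$. By Proposition \ref{sum}, the non-zero classes contribute in absolute value at most
$$\sum_{t\geqslant1}(g-1)g^{t-1}q^{-\kappa t/2}={g-1\over q^{\kappa/2}-g}<1 .$$
Hence $Z_T\neq\varnothing$. The $Z_T$ form a decreasing sequence of closed subsets of the compact set $D(P)$, so they have a common point. This point is $p$-neutral, because every class has finite conductor.

\begin{coro}\label{wild corollary}
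If $p>4e$, then every residue disc contains a $p$-neutral point.
\end{coro}

\noindent{\bf Proof.}
By Lemma \ref{graded} (iii) we can take $g=q$. We have $\kappa\geqslant4$, and $q^2>2q-1$.

\medskip
The case $k'=k$ is Theorem 4.

\section{$K3$ surfaces over number fields}\label{global}

Let $N_0$ be the product of the primes $\leqslant263$.

\begin{prop}\label{good place}
Let $(X,h)$ be a polarized $K3$ surface over a number field $K$, and let $N$ be a multiple of $N_0$. Then the hypothesis of Proposition \ref{criterion} holds at every place $v$ where $(X,h)$ has potentially good reduction.
\end{prop}

\noindent{\bf Proof.}
Let $p$ be the residue characteristic, and let $P\in X(K_v)$. By Proposition \ref{tame good}, all the points of $X(K_v)$ are $\ell$-neutral for $\ell\nmid pN$. If $p$ divides $N$, take $P'=P$.

Otherwise $p>264$. Automorphisms of finite order of the special fibre have order at most $66$. So the image of inertia has order prime to $p$; it is therefore cyclic, of order $e\leqslant66$. Lemma \ref{descent} gives a tame model over an extension with ramification index $e$ and degree dividing $e\varphi(e)$, which is prime to $p$. As $p>4e$, Corollary \ref{wild corollary} gives a $p$-neutral point $P'\in D(P)$. It satisfies (i) by Lemma \ref{disc constant}.

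\begin{theo}\label{absolute}
If $(X,h)$ has potentially good reduction at all finite places, then $N_0$ captures the obstruction on $X$.
\end{theo}

\noindent{\bf Proof.} Combine Propositions \ref{good place} and \ref{criterion}.

\medskip
Now let $X_0$ be a $K3$ surface over $\overline\Q$. A {\it model} of $X_0$ is a $K3$ surface $X$ over a number field $K\subset\overline\Q$ such that $X_{\overline\Q}\simeq X_0$. We say that $X_0$ has {\it finite local monodromy} if some model has finite monodromy at all finite places. The same is then true of every model.

\begin{lemma}\label{polarizations}
There are finitely many polarizations $h_1,\dots,h_s$ of $X_0$ with the following property. Every model $X$ has a polarization $h$ such that $(X_{\overline\Q},h)\simeq(X_0,h_i)$ for some $i$.
\end{lemma}

\noindent{\bf Proof.}
Set $S={\rm Pic}(X_0)$. Let $\mathcal K$ be the ample cone, and let $W$ be the Weyl group, which acts simply transitively on the chambers of the positive cone. The arithmetic group ${\rm O}(S)$ has finitely many conjugacy classes of finite subgroups. In each class where this is possible, choose a subgroup $H_0$ that preserves $\mathcal K$, and a primitive ample class $h_0$ fixed by $H_0$.

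The Galois group of a model acts on $S$ through a finite group $H$ that preserves $\mathcal K$. Write $H=gH_0g^{-1}$. Changing the sign of $g$ if necessary, we have $g\mathcal K=w\mathcal K$ with $w\in W$. Every $\sigma\in H$ preserves both $\mathcal K$ and $w\mathcal K$, so $\sigma w\sigma^{-1}=w$. Hence $h=w^{-1}gh_0$ is a polarization of the model, of the same degree as $h_0$. Finally, ${\rm Aut}(X_0)$ has finitely many orbits on the ample classes of a given degree (a theorem of Sterk; see \cite{H}, Chapter 8, \S4).

\begin{theo}\label{main}
If $X_0$ has finite local monodromy, then there exists an integer $N$ that captures the obstruction on every model of $X_0$.
\end{theo}

\noindent{\bf Proof.}
Fix a model $X_1$ over a number field $K_1$ over which all the $h_i$ are defined. Let $\Sigma$ be the finite set of finite places of $K_1$ at which some $(X_1,h_i)$ does not have good reduction. For each $v_1\in\Sigma$, Proposition \ref{finite} provides an extension of the completion and an integer $M$. Let $C_1$ bound the degrees of these extensions, and set
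$$C_2=[K_1:\Q]\,\max_i|{\rm Aut}(X_0,h_i)|.$$
Let $N$ be the product of $N_0$, of $(C_1C_2)!$, of the integers $M$, and of the residue characteristics of the places in $\Sigma$.

Let $X/K$ be a model, with $h$ as in Lemma \ref{polarizations}. There is a field $K'\supset KK_1$ with $[K':K]\leqslant C_2$ over which $(X,h)$ is isomorphic to some $(X_1,h_i)$. We check the hypothesis of Proposition \ref{criterion} at a finite place $v$ of $K$. Choose a place of $K'$ above $v$, and let $v_1$ be its restriction to $K_1$.

If $v_1\notin\Sigma$, then Proposition \ref{good place} applies. If $v_1\in\Sigma$, then by Proposition \ref{finite} there is an extension of $K_v$ of degree at most $C_1C_2$ over which all $\ell$-primary classes with $\ell\nmid N$ are essentially constant. This degree is prime to $\ell$. By Lemma \ref{constant}, every point of $X(K_v)$ is $\ell$-neutral, and we take $P'=P$.

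\medskip
Recall that a complex projective $K3$ surface has {\it complex multiplication} if its rational transcendental lattice $T$ has dimension $1$ over the field $E$ of its Hodge endomorphisms. Such a surface is defined over $\overline\Q$ (see \cite{PS}).

\begin{coro}\label{CM}
If $X_0$ has complex multiplication, then there exists an integer that captures the obstruction on every model of $X_0$.
\end{coro}

\noindent{\bf Proof.}
The elements of $E$ are absolute Hodge classes (see \cite{D}, Chapter II, \S6). So an open subgroup of the Galois group acts $E$-linearly on $T\otimes\Q_\ell$, and hence acts on $H^2(X_0,\Q_\ell)$ through an abelian group. At a place not above $\ell$, Grothendieck's monodromy operator therefore commutes with a power of Frobenius. But conjugation by this element multiplies the operator by a non-trivial power of $q$. So the operator is zero, and Theorem \ref{main} applies.

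\section{Diagonal quartic surfaces}\label{diagonal section}

Let $X$ be the surface (\ref{quartic}) over $k$. In this section $z$ is the square of the hyperplane class. It has degree $4$, so $\ell$-neutral points are defined for all odd $\ell$.

The space ${\rm Pic}(\overline X)\otimes\Q$ has dimension $20$, and is spanned by the $48$ lines (see \cite{ISZ}). These are defined over the field generated by $\mu_8$ and the fourth roots of the $a_i$, a Galois extension of $2$-power degree. Hence $H^1(k,{\rm Pic}(\overline X))$ is a $2$-group, and for odd $\ell$ we have an injection
\begin{equation}\label{injection}
\{\hbox{normalized classes in }\Br(X)\{\ell\}\}\hookrightarrow\Br(\overline X)\{\ell\}\simeq(\Q_\ell/\Z_\ell)^2 .
\end{equation}

\begin{lemma}\label{symmetry}
Let $P\in X(k)$. Suppose that $P$ is fixed by a linear reflection over $k$ that preserves the quartic form, or that $P$ lies on a line of $X$ defined over $k$. Then $P$ is $\ell$-neutral for all odd $\ell$.
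\end{lemma}

\noindent{\bf Proof.}
A reflection $\rho$ acts by $-1$ on $H^0(X,\Omega^2)$, hence on the transcendental lattice and on $\Br(\overline X)$. It preserves the class of $z$. By (\ref{injection}), we have $\rho^*\A=-\A$ for all normalized $\A$ of odd order, so $\A$ vanishes at the fixed points. In particular, $\A$ vanishes at the points with $x_0=0$. A line defined over $k$ contains such a $k$-point, and $\A$ is constant on the line.

\medskip
Suppose that $p$ is odd. If the valuations of the $a_i$ are all congruent modulo $4$, then $X$ has a smooth diagonal model over $O_k$. Otherwise, rescaling the variables by powers of $\pi^{1/4}$ gives a tame diagonal model over $k(\mu_4,\pi^{1/4})$. Residue discs are taken with respect to this model.

\begin{prop}\label{diagonal local}
If $p$ is odd, then every residue disc $D(P)$ contains a $p$-neutral point.
\end{prop}

\noindent{\bf Proof.}
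Let $t_i=a_ix_i^4$ be the four terms of the equation at $P$. Scale the equation so that their least valuation is $0$.

Suppose first that some $t_i$ is not a unit. Replace $x_i$ by $0$. By Hensel's lemma, we can restore the equation by multiplying a coordinate $x_j$ for which $t_j$ is a unit by an element of $1+\pi O_k$. The new point is in $D(P)$, and it is neutral by Lemma \ref{symmetry}.

Suppose now that all the $t_i$ are units. Then $X$ has good reduction, so $e=1$. If $p\geqslant5$, apply Corollary \ref{wild corollary}. Let $p=3$, so that $\kappa=2$. The group $B_t/B_{t-1}$ is killed by $3$, hence has order at most $9$ by (\ref{injection}). If $q\geqslant27$, Theorem \ref{local} applies with $g=9$.

There remain the cases $q=3$ and $q=9$. We claim that $\overline t_i=\pm\overline t_j$ for some $i\neq j$. This is clear for $q=3$. Write $\F_9=\F_3(\zeta)$ with $\zeta^2=-1$. If the claim failed, the four residues would be $\pm1$, $\pm\zeta$, $\pm(1+\zeta)$ and $\pm(1-\zeta)$. The sum of the first two is $\pm1\pm\zeta$, and the sum of the last two is $\pm1$ or $\pm\zeta$. This contradicts $\sum\overline t_i=0$.

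Rescale the variables so that $P=(1,1,1,1)$ and the coefficients are the $t_i$. The elements of $1+\pi O_k$ are fourth powers, so we may further replace each $t_i$ by any unit with the same residue, and $P$ still reduces to $(1,1,1,1)$. Renumber so that $\overline t_0=\pm\overline t_1$.

If $\overline t_0=\overline t_1$, arrange that $t_0=t_1$. By Hensel's lemma, $D(P)$ contains a point $(1,1,1,\lambda)$. It is fixed by the reflection that exchanges $x_0$ and $x_1$. If $\overline t_0=-\overline t_1$, then $\overline t_2=-\overline t_3$, and we arrange that $t_0=-t_1$ and $t_2=-t_3$. The point $(1,1,1,1)$ of $D(P)$ then lies on the line $x_0=x_1$, $x_2=x_3$. In both cases we conclude by Lemma \ref{symmetry}.

\begin{theo}\label{diagonal}
Let $X$ be a diagonal quartic surface over a number field $K$. Then $2$ captures the obstruction on $X$.
\end{theo}

\noindent{\bf Proof.}
We use the following theorem of Ieronymou \cite{I}: on a diagonal quartic surface over a finite extension of $\Q_p$, a Brauer class of odd order prime to $p$ has constant evaluation on the rational points. (For odd $p$, this also follows from Lemmas \ref{smooth} and \ref{constant}.)

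Let $v$ be a place above $p$, and let $P\in X(K_v)$. Applying this theorem over all finite extensions of $K_v$, we see that such classes are essentially constant. So every point of $X(K_v)$ is $\ell$-neutral for all odd $\ell\neq p$. If $p=2$, take $P'=P$. If $p$ is odd, take for $P'$ a $p$-neutral point of $D(P)$, given by Proposition \ref{diagonal local}. By Lemma \ref{disc constant}, the $2$-primary classes take the same values at $P$ and $P'$. The theorem now follows from Proposition \ref{criterion}.

\end{document}
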